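# The Conjugacy Problem for Subgroups of One-Relator Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The conjugacy problem for one-relator groups was solved very recently. Decidability of conjugacy does not pass to subgroups in general, and Linton and Nyberg-Brodda asked separately whether it holds for subgroups of one-relator groups. We show that every finitely generated subgroup of a one-relator group has decidable conjugacy problem. One can also decide in such a subgroup whether a given element is conjugate to a power of a fixed element.

As in the treatment of Britton reductions in Baumslag groups by Mattes and Weiß, we follow the element that is carried from one cancelling pair of stable letters to the next. In a general one-relator group this element lies in a free group. This allows us to restrict conjugators to a subgroup without a membership algorithm for that subgroup.

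## 1 Introduction

Dehn's *conjugacy problem* [Deh11] asks whether two given elements $u,v$ of a finitely generated group satisfy $y^{-1}uy=v$ for some $y$ in the group. A solution of the word problem serves every finitely generated subgroup as well. For conjugacy this fails, because the conjugator has to be found inside the subgroup. The product $F_2\times F_2$ has finitely generated subgroups with undecidable conjugacy problem [Mil71], and decidability can even be lost in a subgroup of index two [CM77].

Magnus [Mag32] solved the word problem of one-relator groups in 1932. For a long time conjugacy was decided only in special cases. These include groups with torsion [New68], free-by-cyclic groups [BMMV06], ascending HNN extensions of free groups [Log22] and the Baumslag group (see [DMW16]). A preprint of December 2026 [CP26] solves the uniform conjugacy problem for all finitely generated one-relator groups. Its sequel [Iso26] also points to an announcement by Gillis.

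The survey of Linton and Nyberg-Brodda poses a stronger question [LN25, Problem 1.8.2]: do *subgroups* of one-relator groups have decidable conjugacy problem? They stress that the answer might be negative even if it is positive for the groups themselves. Positive answers are known in the following cases.

- If the relator has primitivity rank different from two, all finitely generated subgroups are hyperbolic [Lin25b].
- The same holds for torsion-free one-relator groups without Baumslag–Solitar subgroups, by [OAI26], [JL25] and [Ger96].
- Linton [Lin25b] settled the case of subgroups of mapping tori of free groups.

These results do not cover the subgroups of the Baumslag group $\mathbf G_{1,2}=\langle a,b\mid bab^{-1}a=a^2bab^{-1}\rangle$, for example. Nor is a conjugacy algorithm for the ambient group enough. It produces one conjugator, and one still has to find out whether a coset of a centralizer meets the subgroup. No membership algorithm is available for this purpose (compare [LN25, Problem 1.8.8]).

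**Contribution.** We answer the question for all finitely generated subgroups.

**Theorem A.** *Every finitely generated subgroup of a one-relator group has decidable conjugacy problem.*

The proof is an induction which establishes a second statement at the same time.

**Theorem B.** *For every finitely generated subgroup $L$ of a one-relator group and every fixed $c\in L$, it is decidable whether a given element of $L$ is conjugate in $L$ to a power of $c$.*

One step of our proof has a counterpart in the parallel algorithms of Mattes and Weiß [MW22] for the Baumslag groups $\mathbf G_{p,pq}$. When two Britton-reduced words are multiplied, a single element of an associated subgroup is handed on from one cancelling pair of stable letters to the next. We call it the *carry*. Mattes and Weiß compose these steps into one formula, and they also use the cancellation to determine the only possible conjugator in an associated subgroup. Their carries are integers, stored in power circuits. Ours are elements of a free group, and the composed steps form a partial isomorphism whose fixed points give *all* conjugators in the associated subgroup. This set can be intersected with any finitely generated subgroup of the free group.

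Two obstacles remain for a subgroup $L$. First, the splitting that $L$ inherits can have infinitely generated edge groups. We replace it by a splitting whose edge groups have least possible rank, and show that the two differ locally only along finitely many cyclic subgroups (Lemma 21). Second, elements fixing a vertex can be conjugate through arbitrarily long chains of edge groups. We deal with these by an orbit algorithm (Proposition 11) and by uniqueness of roots (Proposition 19).

Sections 3–5 mainly concern free groups and the ambient group. They may overlap with [CP26], and we claim no priority for them. We prove them in the form that Section 6 requires. The only result from 2026 on which the proof depends is the relative hyperbolicity theorem of [RH26], stated in Theorem 3(e). In contrast to [CP26], our algorithms are not uniform, and we obtain no complexity bound.

## 2 Notation and Preliminaries

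We write $u\sim_L v$ if $u$ and $v$ are conjugate in $L$. The trivial group counts as cyclic. Apart from Theorems 1 and 8, all algorithms are for fixed groups. They may use finitely many constants, for which existence is enough. If an element is known to lie in a finitely generated subgroup of a group with decidable word problem, we can write it in the generators of that subgroup by exhaustive search.

### 2.1 Free groups

Let $F$ be a free group with a finite basis. Unless stated otherwise, *graphs* are finite, labelled by the basis, and folded. We write $\Gamma\times\Delta$ for the fibre product and $\Gamma(K)$ for the based Stallings graph of a finitely generated $K\le F$. The *core* of a graph is the union of its closed paths with nonempty cyclically reduced label.

The *nodes* of a graph are its vertices of degree at least three and its base vertex, if it has one. An *arc* is a reduced path between nodes with no node in its interior. If $K$ has rank $r\geq 1$, then $\Gamma(K)$ has at most $3r$ arcs.

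Put $\overline{\mathrm{rk}}\,K=\max\{0,\mathrm{rk}\,K-1\}$. Let $\rho(\Gamma)$ be the sum of $\max\{0,-\chi\}$ over the components of $\Gamma$. Passing to a subgraph does not increase $\rho$. Deleting an edge from a connected core graph other than a circle decreases $\rho$.

We use the following facts about finitely generated $K,K'\le F$ without comment [Sta83]. Membership is decidable, and intersections of cosets are computable. Only finitely many double cosets $KgK'$ satisfy $K\cap gK'g^{-1}\ne1$. A conjugacy class of $F$ meets $K$ in finitely many conjugacy classes of $K$, and these can be listed.

**Theorem 1** ([BM16], [Bri10]). *Given an automorphism $\theta$ of $F$, one can compute generators of its fixed subgroup. Given also $a,b\in F$, one can decide whether $\theta^k(a)=b$ for some $k\in\mathbb Z$, and whether $\theta^k(a)\sim_F b$ for some $k\in\mathbb Z$.*

**Lemma 2.** *If $\mathrm{rk}\,F\le r$, the size of every finite orbit of $\theta$ on elements or on conjugacy classes divides $N_r=|\mathrm{GL}_r(\mathbb Z/6)|$.*

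*Proof.* Let $q\in\{2,3\}$. The map $\theta^{N_r}$ is trivial on $H_1(F;\mathbb Z/q)$. It therefore has $q$-power order on every finite $q$-quotient of $F$ by a characteristic subgroup. These quotients separate elements and conjugacy classes [LS77, Section I.4]. So the size of a finite orbit of $\theta^{N_r}$ is a power of both $2$ and $3$. ∎

In particular, periodicity is decidable. Hence the orbit problems in Theorem 1 remain decidable if we require $k\ge0$.

### 2.2 One-relator groups

Let $H=\langle X\mid w\rangle$ with $X$ finite and $w$ nontrivial and cyclically reduced. A *Magnus subgroup* is a subgroup generated by a subset of $X$ that omits some letter occurring in $w$.

**Theorem 3.**

- (a) *Magnus subgroups are free on their generators and have decidable membership problem* [Mag32], [LS77].
- (b) *If $E,E'$ are Magnus subgroups, possibly equal, and $h\notin EE'$, then $E\cap hE'h^{-1}$ is cyclic* [Col08, Theorem 2].
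- (c) *Finitely generated subgroups of $H$ are finitely presented* [JL25].
- (d) *If $H$ has torsion, its finitely generated subgroups are hyperbolic* [Lin25b, Theorem 1.4].
- (e) *If $H$ is torsion-free, it is hyperbolic relative to a subgroup $P$ that is trivial or a two-generator one-relator group, and its Magnus subgroups are relatively quasiconvex.*

If $w$ has primitivity rank greater than two, (e) holds with $P=1$ by [Lin25a, Theorem 7.2] and [Lin26, Theorem 4.7]. In primitivity rank two, $P$ is the peripheral subgroup of Louder and Wilton [LW22], and (e) is proved in [RH26].

We use the Magnus–Moldavanskii step in its finitely generated form; see [LS77, Section IV.5] and [LN25].

**Lemma 4.** *A finitely generated torsion-free one-relator group is free or embeds in a torsion-free one-relator group*
$$G=\langle H,t\mid t^{-1}bt=\psi(b)\ \ (b\in B)\rangle. \tag{1}$$
*Here $H$ is a finitely generated one-relator group whose relator is shorter than the original one, and $\psi\colon B\to A$ is an isomorphism of Magnus subgroups of $H$.*

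### 2.3 The induction hypothesis

For subgroups $E,E'$ and elements $g,g'$ of a group, put
$$\mathrm{Tr}_{E,E'}(g,g')=\{e\in E\mid g^{-1}eg'\in E'\}.$$
This set is empty or a right coset of $E\cap gE'g^{-1}$. The *transporter problem* is the following.

> **Constant:** Subgroups $E,E'$.
> **Input:** Elements $g,g'$.
> **Output:** Finitely many generators of $E\cap gE'g^{-1}$, and an element of $\mathrm{Tr}_{E,E'}(g,g')$ or the answer that there is none.

For $E=1$ this is the membership problem for $E'$. We call a finitely generated torsion-free group with decidable word problem *tame* if it satisfies three conditions.

- **(T1)** The transporter problem is solvable for every pair of cyclic subgroups.
- **(T2)** For almost all primes $q$, the equation $x^q=y^q$ implies $x=y$. Every nontrivial element is a $q$-th power for only finitely many primes $q$.
- **(T3)** For every finitely generated subgroup $L$ and every $c\in L$, conjugacy in $L$ and conjugacy in $L$ into $\langle c\rangle$ are decidable.

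Free groups of finite rank are tame, and tameness passes to finitely generated subgroups. Our task is to show that the group $G$ in (1) is tame whenever $H$ is.

## 3 Inert partial isomorphisms

### 3.1 Inert subgroups

A finitely generated subgroup $D\le F$ is *strongly inert* if $\rho(\Gamma\times\Gamma(D))\le\rho(\Gamma)$ for all graphs $\Gamma$. Equivalently,
$$\sum_{KgD}\overline{\mathrm{rk}}\,(K\cap gDg^{-1})\le\overline{\mathrm{rk}}\,K$$
for all finitely generated $K\le F$. We simply say *inert*. A *partial isomorphism* of $F$ is an isomorphism $\varphi\colon D\to D'$ of finitely generated subgroups. It is *inert* if $D$ and $D'$ are.

**Lemma 5.** *Let $D$ be inert in $F$ and $\Delta=\Gamma(D)$.*

- (a) *Free factors of $F$ and inert subgroups of $D$ are inert in $F$. If $K\le F$ is finitely generated, then $K\cap D$ is inert in $K$.*
- (b) *If $g\notin D$, then $D\cap gDg^{-1}$ is cyclic.*
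- (c) *If $\Lambda$ is connected and $\Lambda^*$ is a nonempty subgraph of $\Lambda\times\Delta$, then $\chi(\Lambda^*)\ge\chi(\Lambda)$. In case of equality, either both are trees or neither has a tree component.*
- (d) *The subgroup $D*\langle z\rangle$ is inert in $F*\langle z\rangle$.*

*Proof.* Part (a) follows from the definition. For (b) take $K=D$, so that the trivial double coset already attains the bound.

In (c), if $\Lambda$ is a tree, then $\Lambda^*$ is a forest. Otherwise let $n$ be the number of tree components of $\Lambda^*$. Then $\chi(\Lambda^*)=n-\rho(\Lambda^*)\ge n+\chi(\Lambda)$.

For (d), let $\Theta$ be the core of $\Gamma\times\Gamma(D*\langle z\rangle)$ and let $\Gamma_0$ be its image in $\Gamma$. Each $z$-edge of $\Gamma_0$ has exactly one preimage in $\Theta$. Apply (c) to the components of $\Gamma_0$ with the $z$-edges removed. This gives $-\chi(\Theta)\le-\chi(\Gamma_0)\le\rho(\Gamma)$. ∎

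**Lemma 6.** *Let $K^*\le K\le F$ both have rank $r\ge2$, with $K^*$ inert in $F$. Then the natural map $\beta\colon\Gamma(K^*)\to\Gamma(K)$ is onto. Let $\Lambda$ arise from $\Gamma(K)$ by deleting the interiors of some arcs that have exactly one lift. Then equality holds in Lemma 5(c) for every component of $\Lambda$ and its preimage. Moreover, $\beta$ maps the core of $\beta^{-1}\Lambda$ onto the core of $\Lambda$.*

*Proof.* By inertia, the image of $\beta$ has $\rho\ge r-1$. It is connected and contains the base vertex, so it is all of $\Gamma(K)$. Now Lemma 5(c) applies to each component of $\Lambda$. Since $\chi(\beta^{-1}\Lambda)=\chi(\Lambda)$, equality holds for all of them.

Let $\Lambda_i$ be a component that is not a tree. The image of the core of $\beta^{-1}\Lambda_i$ lies in the core of $\Lambda_i$, contains a cycle, and has $\rho\ge\rho(\Lambda_i)$. So it is the whole core. ∎

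The next lemma says that long paths lift at most once, unless they follow a cycle with a short period.

**Lemma 7.** *Let $D$ be inert, let $\Delta=\Gamma(D)$ have $n$ edges, and suppose that $\rho(\Gamma\times\Delta)=\rho(\Gamma)$. Let $\gamma$ be a reduced path in $\Gamma$ of length greater than $2n^2$ with two distinct lifts to non-tree components of $\Gamma\times\Delta$. Then $\gamma$ has a subpath with cyclically reduced label $x$, where $1\le|x|\le2n^2$, such that this subpath and its two lifts extend to closed paths labelled by powers of $x$.*

*Proof.* The two lifts define a path in $\Delta\times\Delta$, which repeats an oriented edge. So there is a subpath of $\gamma$, starting at some vertex $v$, whose label $x$ is cyclically reduced, has length at most $2n^2$, and is read by the two lifts along closed paths at vertices $\delta_1\ne\delta_2$ of $\Delta$. It suffices to show that a power of $x$ labels a closed path at $v$.

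Suppose not, and complete $\Gamma$ to a covering of the rose by attaching trees. The rays labelled $x^{\infty}$ and $x^{-\infty}$ from $v$ both leave $\Gamma$. They are eventually disjoint, because no nontrivial element of $F$ is conjugate to its inverse. For large $m$, add the path from $vx^{-m}$ to $vx^m$ to $\Gamma$ and identify its two ends, which are distinct leaves. The result is folded, and $\rho$ has grown by at most one.

In the fibre product, $(vx^{-m},\delta_i)$ is identified with $(vx^m,\delta_i)$ for $i=1,2$. Each of these pairs lies in a non-tree component, so $\rho$ grows by at least two. This contradicts inertia. ∎

### 3.2 Fixed points

The separation of long and short arcs in the next proof is modelled on Mutanguha's work on injective endomorphisms [Mut21]. Lemma 7 makes it applicable to partial maps.

**Theorem 8.** *The following problem is solvable.*

> **Input:** A basis of $F$ and an inert partial isomorphism $\varphi\colon D\to D'$ of $F$.
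> **Output:** Finitely many generators of $\mathrm{Fix}(\varphi)=\{a\in D\mid\varphi(a)=a\}$.

*Proof.* We use induction on $r=\mathrm{rk}\,F$. The case $r\le1$ is clear. A *reduction* is an inert subgroup $F'$ of rank less than $r$ that contains $\mathrm{Fix}(\varphi)$. Given a reduction, restrict $\varphi$ to $F'\cap\varphi^{-1}(F'\cap D')$. By Lemma 5(a) this is an inert partial isomorphism of $F'$, and induction applies.

Put $K_0=F$ and $K_{k+1}=\varphi(K_k\cap D)$, so that $K_k$ is the domain of $\varphi^{-k}$. This is a descending chain of inert subgroups containing $\mathrm{Fix}(\varphi)$. We describe a search that finds either a reduction or some $k$ with $K_{k+1}=K_k$. In the second case $\varphi^{-1}$ restricts to an injective endomorphism of $K_k$ with inert image. Running the search again on this endomorphism gives a reduction, or a subgroup containing $\mathrm{Fix}(\varphi)$ on which $\varphi$ is an automorphism. Theorem 1 then finishes the computation.

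We may assume that every $K_k$ has rank $r$. Put $\Gamma_k=\Gamma(K_k)$ and $\Gamma'_k=\Gamma(K_k\cap D)$, with natural maps
$$\alpha\colon\Gamma'_k\to\Gamma_k,\qquad\omega\colon\Gamma_{k+1}\to\Gamma_k.$$
The *period* of an arc is the least length of a cyclically reduced word $x$ such that the arc lies on a closed path labelled by a power of $x$. It is $\infty$ if there is no such word.

All $O$-constants below are computable from $\varphi$ and independent of $k$. Let $\lambda_0$ be sufficiently large in terms of them. A pair $(k,\lambda)$ with $\lambda\ge\lambda_0$ is a *gap* if the interval $(\lambda,\lambda^5]$ contains no length of an arc of $\Gamma_k$, $\Gamma'_k$ or $\Gamma_{k+1}$, and no period of an arc of $\Gamma_k$. For a gap, arcs of length at most $\lambda$ are *short* and the others are *long*.

An arc of $\Gamma_k$ is *avoided* if no reduced closed path representing an element of $\mathrm{Fix}(\varphi)$ crosses it. Deleting an avoided arc gives a proper free factor of $K_k$, which is a reduction. The search runs through all gaps, tests whether $K_{k+1}=K_k$, and tests the conditions in Steps 2 and 3.

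**Step 1: $\varphi$ matches long arcs.** View the universal cover $\tilde\Gamma(K)$ as the convex hull of $K$ in the Cayley tree. Its nodes, meaning the lifts of the nodes of $\Gamma(K)$, are the medians of triples in $K$. The map $\varphi$ extends to an equivariant quasi-isometry $\tilde\varphi\colon\tilde\Gamma(D)\to\tilde\Gamma(D')$. Up to an error $O(1)$, it preserves geodesics, medians and nearest-point projections, and so does its coarse inverse. Hence it matches the nodes of $\tilde\Gamma'_k$ and $\tilde\Gamma_{k+1}$ up to $O(1)$.

Call a component of the complement of the open long arcs a *cluster*. The nodes of a cluster are joined by chains of nodes with steps at most $\lambda$, while different clusters are more than $\lambda^5$ apart. So $\tilde\varphi$ induces a bijection of clusters. It preserves betweenness, since betweenness is detected by medians. Thus the trees obtained by collapsing the clusters are equivariantly isomorphic. We obtain a bijection between the long arcs of $\Gamma'_k$ and those of $\Gamma_{k+1}$ such that each $g\in K_k\cap D$ crosses an arc as often as $\varphi(g)$ crosses its partner. The same holds for conjugacy classes.

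**Step 2: a long arc of $\Gamma_k$ of period at most $\lambda$ is avoided.** Let $a\in\mathrm{Fix}(\varphi)$. Let $\mathcal B$ be the set of axes $\ell$ of nontrivial elements of $K_k$ with two properties: the stabilizer of $\ell$ in $F$ is generated by an element of translation length at most $\lambda$, and $\ell\cap[1,a]$ contains a long arc of $\tilde\Gamma_k$. We must show that $\mathcal B$ is empty.

Write $\ell\cap[1,a]=[u_\ell,v_\ell]$. Distinct members of $\mathcal B$ overlap in length at most $2\lambda$. So $\mathcal B$ is finite, and the points $u_\ell$ are more than $\lambda^4$ apart. Since $\ell$ contains a long arc,
$$\text{every nontrivial element of }K_k\text{ with axis }\ell\text{ has translation length}>\lambda^5. \tag{2}$$

Let $\ell\in\mathcal B$ have stabilizer $\langle g\rangle$. As $[1,a]\subseteq\tilde\Gamma(D)$, the pigeonhole principle gives $g^p\in D$ with $1\le p=O(1)$. Let $\ell'$ be the axis of $g'=\varphi(g^p)$. The element $g'$ has translation length $O(\lambda)$ and a nontrivial power in $K_{k+1}$. Moreover, $\ell'\cap[1,a]$ has length at least $\lambda^4$.

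Suppose that this overlap contains no long arc of $\tilde\Gamma_k$. Then it projects to the short arcs, which have $O(\lambda)$ vertices, so $g'^j\in K_k$ for some $1\le j=O(\lambda)$. We have $K_{k+1}=\{h\in K_k\mid\varphi^{-k}(h)\in D'\}$. An element with a nontrivial power in $D'$ has such a power with exponent $O(1)$. Therefore $g'^{jq}\in K_{k+1}$ for some $1\le q=O(1)$. It follows that $g^{pjq}\in K_k$, contrary to (2).

So the overlap contains a long arc. Its period is $O(\lambda)$, hence at most $\lambda$ by the gap condition. An axis through this arc that realizes its period must coincide with $\ell'$, because the overlap is so long. Thus $\ell'\in\mathcal B$.

The points $\tilde\varphi(u_\ell)$ and $\tilde\varphi(v_\ell)$ lie within $O(1)$ of $u_{\ell'}$ and $v_{\ell'}$. So $\ell\mapsto\ell'$ strictly preserves the order of $\mathcal B$ along $[1,a]$, and hence is the identity. In particular $\varphi(g^p)=g^{p'}$ for some $p'$. The point $v_\ell$ lies within $O(\lambda)$ of $g^{pi}u_\ell$ for some $|i|\ge\lambda^3$. Applying $\tilde\varphi$ shows that it also lies within $O(\lambda)$ of $g^{p'i}u_\ell$. Therefore $p'=p$, and $g^p\in\mathrm{Fix}(\varphi)\le K_k$. This contradicts (2).

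**Step 3: counting crossings.** Assume that Step 2 finds no arc. By Lemmas 6 and 7, every long arc of $\Gamma_k$ has exactly one lift under $\alpha$. Delete the interiors of these lifts from $\Gamma'_k$. Every remaining component contains a node. This is clear if it contains a cycle. If it is a tree, then by Lemma 6 it is the whole preimage of a tree, so it contains the base vertex or meets at least three ends of deleted lifts.

Hence no arc of $\Gamma'_k$ contains two of these lifts. An arc containing none has length $O(\lambda)$ and is short. So $\alpha$ matches long arcs bijectively. With Step 1 we get a bijection $e\mapsto e''$ from the long arcs of $\Gamma_k$ to those of $\Gamma_{k+1}$.

Let $\Omega_{ef}$ be the number of times $\omega(f'')$ crosses $e$. Say that $f$ *covers* $e$ if $\Omega_{ef}>0$. If $a\in\mathrm{Fix}(\varphi)$ crosses $e$ exactly $x_e$ times, then $a=\varphi(a)$ also crosses $e''$ exactly $x_e$ times. Thus $x_e=\sum_f\Omega_{ef}x_f$.

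Let $\mathcal F$ be the set of long arcs that start an infinite sequence in which each arc covers the next. An arc covering a member of $\mathcal F$ lies in $\mathcal F$. For $f\in\mathcal F$ we have $c_f=\sum_{e\in\mathcal F}\Omega_{ef}\ge1$, and
$$\sum_{f\in\mathcal F}x_f=\sum_{f\in\mathcal F}c_fx_f.$$
So every $f\in\mathcal F$ with $c_f\ge2$ is avoided.

**Step 4: the search terminates.** Call a sequence of graphs *convergent* if they have the same pattern of nodes and arcs, and every arc has either a constant label or a length tending to infinity. Its *weight* is the number of edges in the core of the union of the constant arcs.

Among all convergent subsequences of $(\Gamma_k)$, choose one of least weight and write it as $(\Gamma_{k+1})_{k\in I}$. Thin out $I$ so that $(\Gamma_k)_{k\in I}$ and $(\Gamma'_k)_{k\in I}$ converge too, and so that each period is constant or tends to infinity. For large $\lambda$ and then large $k\in I$, the pair $(k,\lambda)$ is a gap whose short arcs are the constant ones. Suppose that Steps 2 and 3 find no arc for this gap. We show that $K_{k+1}=K_k$.

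All $c_f$ equal $1$ and $\omega$ is onto. So each arc in $\mathcal F$ has exactly one lift under $\omega$, and each $f''$ with $f\in\mathcal F$ contains exactly one of these lifts. Let $\Lambda$ be $\Gamma_k$ without the interiors of the arcs in $\mathcal F$. Let $\Sigma$ and $\Sigma''$ be the cores of $\Lambda$ and $\omega^{-1}\Lambda$. By Lemma 6, $\omega$ maps $\Sigma''$ onto $\Sigma$, and $\chi(\Sigma'')=\chi(\Sigma)$.

By Step 1, applied to conjugacy classes, $f''\subseteq\Sigma''$ implies $f\subseteq\Sigma$. So every long arc in $\Sigma$ is covered by a long arc in $\Sigma$. If there were one, the covering relation would have a cycle outside $\mathcal F$, which is impossible. Hence $\Sigma$ and $\Sigma''$ are the cores of the unions of the short arcs.

By minimality of the weight, $\Sigma''\to\Sigma$ is bijective on edges. Since the Euler characteristics agree, it is an isomorphism. By Lemma 6, $\omega$ is then a homotopy equivalence over every component of $\Lambda$. The remaining arcs lift exactly once, so $\omega$ is a homotopy equivalence and $K_{k+1}=K_k$. ∎

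### 3.3 Orbits

In this subsection $\varphi\colon D\to D'$ is a fixed inert partial isomorphism. Schreier graphs may be infinite.

**Lemma 9.** *If the Schreier graphs of $F$-sets $\mathcal X_1\leftarrow\mathcal X_2\leftarrow\cdots$ have first Betti number at most $n$, so does the Schreier graph of their inverse limit. In particular, a descending chain of subgroups of rank at most $n$ has an intersection of rank at most $n$.*

*Proof.* A finite subgraph of the limit embeds in the Schreier graph of $\mathcal X_k$ for large $k$. ∎

**Proposition 10.** *Given $a,b\in F$, it is decidable whether $\varphi^k(a)=b$ for some $k\ge0$.*

*Proof.* Let $D^+$ and $D^-$ be the subgroups on which all positive, respectively all negative, powers of $\varphi$ are defined. They are finitely generated by Lemmas 5(a) and 9. If $a\notin D^+$ or $b\notin D^-$, then the forward orbit of $a$ or the backward orbit of $b$ ends, and we compute it. Otherwise $\varphi^k(a)=b$ forces $a,b\in D^+\cap D^-$. On this subgroup $\varphi$ is an automorphism, and Theorem 1 applies. ∎

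For nontrivial conjugacy classes of $F$, write $\mathbf a\to\mathbf b$ if some $d\in D\cap\mathbf a$ has $\varphi(d)\in\mathbf b$. Each class has finitely many neighbours, and they are computable.

Let $Z\subseteq F\setminus\{1\}$ be finite. A nontrivial class is *$Z$-special* if it contains an element commuting with a member of $Z$, and *regular* otherwise. This property is decidable and invariant under nonzero powers and roots. The groups $D$ and $D'$ meet the conjugates of a cyclic subgroup in finitely many conjugacy classes of cyclic subgroups. So there is a finite set $Z^*\supseteq Z$ such that all neighbours of $Z$-special classes are $Z^*$-special.

**Proposition 11.** *There is a finite set $Z_1$ such that the following hold for every finite $Z\supseteq Z_1$.*

- (a) *An element of a regular class fixes at most one point of $F/D$ and at most one point of $F/D'$.*
- (b) *Given regular classes $\mathbf a,\mathbf b$, it is decidable whether there is a path $\mathbf a\to\cdots\to\mathbf b$ of regular classes, possibly of length zero.*

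Rank bounds for stabilizers of paths, as in the following proof, are also used in [Lin25a] and [OAI26].

*Proof.* We may assume $r=\mathrm{rk}\,F\ge2$. By Lemma 5(b), the elements violating (a) lie in finitely many conjugacy classes of cyclic subgroups. We put generators of these into $Z_1$.

Consider the Bass–Serre tree of $\langle F,s\mid s^{-1}ds=\varphi(d)\ (d\in D)\rangle$. Its base vertex $o$ has stabilizer $F$, outgoing edges $F/D$ and incoming edges $F/D'$. An element $g\ne1$ fixing a vertex $yo$ determines there the class of $y^{-1}gy$ in $F$. Paths of classes correspond to directed paths fixed by an element. Call a directed path *thick* if its stabilizer is not cyclic. A ray is thick if all its finite subpaths are.

*Claim: after enlarging $Z_1$, every directed path along which some element has only regular classes is thick.*

Consider the $F$-set of thick paths of length $k$ that end in $o$, and let $\Theta_k$ be the core of its Schreier graph. Let $\Delta=\Gamma(D)$. The stabilizers of the extensions of these paths by one edge are described by $\Theta_k\times\Delta$. So $\rho(\Theta_{k+1})=\rho(\Theta_k\times\Delta)\le\rho(\Theta_k)\le r-1$. In particular, $\Theta_k$ is finite, has at most $3r$ arcs, and has first Betti number at most $2r$.

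Suppose that $g\ne1$ fixes a path of length $k+1$ that is not thick, although its first $k$ edges form a thick path. Then the class of $g$ at the last vertex but one runs around a circle component $Y$ of the core of $\Theta_k\times\Delta$. It suffices to show that the labels of all such circles, for all $k$, are powers of words of bounded length.

For large $k$ we have $\rho(\Theta_k\times\Delta)=\rho(\Theta_k)$. Then every arc of $\Theta_k$ lifts to the core of a component with $\rho>0$, since otherwise deleting the arc would contradict inertia. If $Y$ passes over an arc longer than the bound in Lemma 7, that arc has two lifts, and the lemma bounds the period of $Y$. If it does not, $Y$ has bounded length. This proves the claim.

By Lemma 9, the Schreier graphs of the thick rays starting in $o$ and of those ending in $o$ have finite cores. We use these cores as constants. We can thus test whether an element of $\mathbf a$ fixes a thick ray starting in $o$. If none does, the regular path starting from $\mathbf a$ ends, by the claim. It is unique by (a), and we follow it. We treat $\mathbf b$ and rays ending in $o$ in the same way.

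Now assume that both tests succeed. The fibre product of the two cores is finite. So there are only finitely many orbits, say $N$, of pointed directed lines with two thick halves and nontrivial stabilizer. Their stabilizers are finitely generated.

Suppose that a shortest regular path from $\mathbf a$ to $\mathbf b$ has length $n\ge N$. Lift it to a path $v_0,\dots,v_n$ fixed by an element $g$. This element fixes a thick ray from $v_0$ and a thick ray into $v_n$. By (a), both contain the path, so their union is a line $\ell$. Both halves of $\ell$ at each $v_i$ are thick. Two of the pointed lines $(\ell,v_i)$ therefore lie in the same orbit, and $\ell$ is invariant under a forward translation $\tau$.

For each of the $N$ pointed lines that admits a forward translation $\tau$, we take as constants $\tau$, the pointwise stabilizer $S$, and the embeddings of $S$ into $F$ at the vertices of one period. The class of $g\in S$ at $\tau^jv$ is the class of $\tau^{-j}g\tau^j$ at $v$. There are finitely many classes of $S$ that give $\mathbf a$ at the marked vertex. For each of them, Theorem 1 decides whether $\mathbf b$ occurs at or after that vertex, and if so we find its first position. The maximum of these positions and $N$ bounds the length of a shortest regular path from $\mathbf a$ to $\mathbf b$. This proves (b). ∎

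## 4 Magnus subgroups

In this section $H=\langle X\mid w\rangle$ is torsion-free and $P$ is as in Theorem 3(e). Strong inertia for Magnus subgroups goes back to Linton [Lin25a]. We derive the form we need using $L^2$-Betti numbers [Lüc02].

**Lemma 12.** *Let $E$ be a Magnus subgroup and $h\in H$. If $K\le H$ is finitely generated and free, then $K\cap hEh^{-1}$ is inert in $K$. Moreover, $P\cap hEh^{-1}$ is cyclic.*

*Proof.* By Lemma 5(a) we may assume that $E$ omits exactly one letter $x$. Let $Y$ be the Cayley complex and $Y_0$ the forest formed by all vertices and all edges not labelled $x$. The chain complex of $(Y,Y_0)$ is $\mathbb ZH\to\mathbb ZH$, in degrees two and one, with the map given by multiplication by $\partial w/\partial x$. This element is nonzero because the relator labels a simple cycle [Wei72].

The group $H$ is locally indicable [Bro84], hence right orderable. So the multiplication is injective on $\ell^2H$ [Lnl92]. For any subgroup $K$, it is then injective on $\mathcal N(K)\otimes_{\mathbb ZK}\mathbb ZH\subseteq\ell^2H$, where $\mathcal N(K)$ is the group von Neumann algebra. Thus the first $L^2$-homology of the $K$-space $Y_0$ injects into that of $Y$. Taking dimensions gives
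$$\sum_{KhE}\overline{\mathrm{rk}}\,(K\cap hEh^{-1})\le b_1^{(2)}(K).$$
The right-hand side equals $\overline{\mathrm{rk}}\,K$ for free $K$. Applying this to all finitely generated subgroups of $K$ proves the first assertion. The second follows from $b_1^{(2)}(P)=0$ [DL07]. ∎

Below, *length* and *distance* refer to the finite set $X$, whereas *geodesics* are taken in the hyperbolic Cayley graph with respect to $X\cup P$. A subgroup $E$ is *$\sigma$-quasiconvex* if all vertices of geodesics between elements of $E$ lie within distance $\sigma$ of $E$. Relative quasiconvexity means that this holds for some $\sigma$. An element is *parabolic* if it is conjugate into $P$, and *loxodromic* otherwise. By [Osi06, Theorems 3.26, 3.23 and 4.25], there are constants $\nu,\kappa\ge1$ and $\delta>0$ with the following properties.

- **(O1)** Every vertex on a side of a geodesic triangle lies within distance $\nu$ of a vertex on another side.
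- **(O2)** Let $p,p'$ be geodesics whose corresponding endpoints have distance at most $k$, where $k\ge1$. Then each vertex of $p$ lies within $\kappa k$ of a vertex of $p'$. Each edge of $p$ of length greater than $\kappa k$ lies in the same coset of $P$ as an edge of $p'$, and the corresponding endpoints of these edges have distance at most $\kappa k$.
- **(O3)** If $h$ is loxodromic, a geodesic from $1$ to $h^n$ has at least $\delta|n|$ edges.

In (O2), the general case follows from the case $k=1$ by moving the endpoints one letter at a time.

**Lemma 13.**

- (a) *Every cyclic subgroup $\langle h\rangle$ is $\sigma$-quasiconvex for some $\sigma$. For loxodromic $h$, such a $\sigma$ is computable from the length of $h$.*
- (b) *If $E,E'$ are $\sigma$-quasiconvex and $E\cap gE'g^{-1}$ contains a loxodromic element, then $EgE'$ contains an element of length at most $2\sigma+2\nu$.*
- (c) *If $E$ is $\sigma$-quasiconvex and $E\cap gPg^{-1}\ne1$, then $EgP$ contains an element of length at most $\sigma$.*

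*Proof.* (a) The parabolic case follows from (O2). Let $h$ be loxodromic. By (O3) and the Morse lemma, each vertex of a geodesic $p$ between powers of $h$ is at most $R$ edges away from a power of $h$, with $R$ computable. From a vertex $v$ of $p$, move $R+2\nu+1$ edges along $p$ in both directions, stopping at an endpoint if necessary. Join the two vertices reached to nearest powers $h^i$ and $h^j$.

By (O1), $v$ lies within $2\nu$ of a vertex of a geodesic from $h^i$ to $h^j$. By (O3), $|i-j|$ is computably bounded. Comparing that geodesic with a trivial path in (O2) bounds the distance from $v$ to $h^i$.

(b) Let $e$ be the loxodromic element. For large $n$, (O1) and (O3) show that a middle vertex of a geodesic from $1$ to $e^n$ lies within $2\nu$ of a vertex of a geodesic from $g$ to $e^ng\in gE'$. So $E$ and $gE'$ have distance at most $2\sigma+2\nu$.

(c) Let $1\ne e\in E\cap gPg^{-1}$. The vertices $g$ and $e^ng$ are joined by an edge whose length tends to infinity with $n$. By (O2), a geodesic from $1$ to $e^n$ meets $gP$ for large $n$. ∎

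**Proposition 14.** *Let $E,E'$ be Magnus subgroups.*

- (a) *There are finitely many cyclic subgroups of $E$ such that every parabolic element of $E$, and every element of $E\cap hE'h^{-1}$ with $h\notin EE'$, is conjugate in $E$ into one of them.*
- (b) *Given $h\in H$, one can compute a finite subset of $E$ with the following property. If $h$ is loxodromic, every element of $E$ conjugate to $h$ in $H$ is conjugate in $E$ to a member of this subset.*

*Proof.* For parabolic elements, (a) follows from Lemmas 13(c) and 12. For loxodromic elements, it follows from Lemma 13(b) and Theorem 3(b).

In (b), suppose that $h$ is loxodromic and $ghg^{-1}\in E$. By Lemma 13(a) and (b), we have $g\in Eb\langle h\rangle$ for some $b$ of computably bounded length. We list all $bhb^{-1}$ that lie in $E$, for $b$ within this bound. ∎

**Proposition 15.** *Suppose that $H$ satisfies (T1). If each of $E,E'$ is cyclic or a Magnus subgroup, then their transporter problem is solvable.*

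*Proof.* Both subgroups have decidable membership problem, are $\sigma$-quasiconvex for some $\sigma$, and meet conjugates of $P$ in cyclic groups. For $b_1,b_2$ of length at most $\sigma$, each of the sets $P\cap b_1^{-1}Eb_2$ and $P\cap b_1^{-1}E'b_2$ is therefore empty or a coset of a cyclic group. We take these sets as constants.

Let the inputs $h,h'$ have length at most $k$, where $k\ge1$, and put $R=\kappa k+2\sigma$. We build a finite graph whose vertices are the cosets $sE'$ with $|s|\le R$. Each edge from $C$ to $C'$ is labelled by some $f\in E$ with $fC'=C$. First we include all such edges with $|f|\le R$.

Next consider all $b_1,\dots,b_4$ of length at most $\sigma$ and all $y,y'$ of length at most $\kappa k$. By (T1) we can compute
$$\{g\in P\cap b_1^{-1}Eb_2\mid y^{-1}gy'\in P\cap b_3^{-1}E'b_4\}. \tag{3}$$
If this set is nonempty, it has the form $\langle g_0\rangle g_1$. We then add a loop $b_1g_0b_1^{-1}$ at $b_1yb_3^{-1}E'$ and an edge $b_1g_1b_2^{-1}$ from there to $b_2y'b_4^{-1}E'$.

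We claim that $\mathrm{Tr}_{E,E'}(h,h')$ is the set of labels of paths from $hE'$ to $h'E'$, where edges may be traversed backwards with the inverse label. One inclusion is clear. For the other, let $eh'E'=hE'$ with $e\in E$. Take a geodesic $p_0,\dots,p_m$ from $1$ to $e$ and a geodesic $p'$ from $h$ to $eh'$. Choose $e_i\in E$ within $\sigma$ of $p_i$, with $e_0=1$ and $e_m=e$.

By (O2), each $C_i=e_i^{-1}hE'$ is a vertex of our graph. The element $f_i=e_{i-1}^{-1}e_i$ maps $C_i$ to $C_{i-1}$. If the edge from $p_{i-1}$ to $p_i$ has length at most $\kappa k$, then $|f_i|\le R$. Otherwise $p'$ has an edge from $p_{i-1}y$ to $p_iy'$, with $y,y'\in P$ of length at most $\kappa k$. Choose $b_1,\dots,b_4$ of length at most $\sigma$ with
$$p_{i-1}=e_{i-1}b_1,\qquad p_i=e_ib_2,\qquad p_{i-1}yb_3^{-1}\in hE',\qquad p_iy'b_4^{-1}\in hE'.$$
Then $b_1^{-1}f_ib_2$ lies in the set (3), so $f_i$ labels a path from $C_{i-1}$ to $C_i$. This proves the claim.

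The same argument shows that the closed paths at $hE'$ give $E\cap hE'h^{-1}$. The output can be read off from a spanning forest. ∎

## 5 Britton reductions and carries

From now on $G$ is as in (1) and $H$ is tame. Let $T$ be the Bass–Serre tree. Its edge $\varepsilon_0$ leads from $t^{-1}H$ to $H$ and has stabilizer $A$. The edge $t\varepsilon_0$ leaves $H$ and has stabilizer $B$. We can compute geodesics in $T$ by Britton reductions.

### 5.1 The carry map

**Lemma 16.** *Let each of $E,E'$ be $A$, $B$ or a cyclic subgroup of $H$. Then their transporter problem is solvable in $G$. Moreover, $A\cap uAu^{-1}$ is inert in $A$ for all $u\in G$.*

*Proof.* Write $g=h_0t^{\delta_1}h_1\cdots t^{\delta_n}h_n$ in Britton-reduced form, and likewise $g'$ with coefficients $h'_i$. If the two sequences of stable letters differ, the transporter is empty. Otherwise, reducing $g^{-1}eg'$ from the middle produces the carries
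$$e_0=e,\qquad e_i=\psi^{\delta_i}\bigl(h_{i-1}^{-1}e_{i-1}h'_{i-1}\bigr).$$
By Britton's Lemma, $e$ lies in the transporter exactly when all carries are defined and $h_n^{-1}e_nh'_n\in E'$.

By Proposition 15, the domain of each step is empty or a computable coset in a free group. On such a coset, the step has the form $da\mapsto\theta(d)a'$ for a computable isomorphism $\theta$. Maps of this form can be composed effectively. The domain of the composition is the transporter. Taking $g'=g$ gives $E\cap gE'g^{-1}$.

The group $A\cap uAu^{-1}$ is the pointwise stabilizer of the path from $\varepsilon_0$ to $u\varepsilon_0$. By Lemma 12, extending a path by one edge replaces its stabilizer by an inert subgroup. Now use Lemma 5(a). ∎

Let $u,v\in G$, and suppose that some $a_0\in A$ has $a_1=u^{-1}a_0v\in A$. As in [BMMV06], we use an extra letter $z$ to turn $a\mapsto u^{-1}av$ into a homomorphism. The *carry map* is the partial isomorphism
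$$\Phi_{u,v}\colon(A\cap uAu^{-1})*\langle a_0z\rangle\to(u^{-1}Au\cap A)*\langle a_1z\rangle,\qquad d\mapsto u^{-1}du,\quad a_0z\mapsto a_1z$$
of $A*\langle z\rangle$. It is computable and inert by Lemmas 16 and 5(d). For $a\in A$, it is defined on $az$ exactly when $u^{-1}av\in A$, and then
$$\Phi_{u,v}(az)=(u^{-1}av)z. \tag{4}$$

**Proposition 17.** *The following problem is decidable.*

> **Input:** Elements $u,v\in G$ and finitely many generators of a subgroup $E\le A$.
> **Question:** Is there some $a\in E$ with $a^{-1}ua=v$?

*Proof.* If $\mathrm{Tr}_{A,A}(u,v)$ is empty, the answer is no. Otherwise, by (4), we have to decide whether $Ez$ meets $\mathrm{Fix}(\Phi_{u,v})$. This subgroup is computable by Theorem 8. ∎

### 5.2 Cyclic subgroups

**Proposition 18.** *The group $G$ satisfies (T1).*

*Proof.* Fix $c,d\in G$. We study the equation $c^mg'=gd^n$. If both $c$ and $d$ fix a vertex, we conjugate them into $H$ and apply Lemma 16.

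Suppose that exactly one of them fixes a vertex, say $dx=x$. Then $c^mg'x=gx$, which bounds $|m|$ by the distance of $g'x$ and $gx$. Membership in $\langle d\rangle$ is decidable by the first case, and $\langle c\rangle\cap g\langle d\rangle g^{-1}=1$.

Let both be hyperbolic. It suffices to decide, for $c^{\pm1}$ and $d^{\pm1}$, whether there is a solution with $m,n\ge0$. Indeed, taking $g'=cg$ then also tells us whether the intersection is nontrivial. In that case we find a nontrivial element $c^m$ of it by search, and a generator by testing smaller exponents, since translation lengths determine $|n|$ from $m$. By splitting $m$ and $n$ into residue classes, we may assume that $c$ and $d$ have the same translation length.

Fix an edge $\varepsilon$ on the axis of $c$ and a fundamental segment $J$ on the axis of $d$. For a solution, consider the segment from $\varepsilon$ to $c^m\varepsilon$ and the segment from $gJ$ to $gd^nJ=c^mg'J$. The distances between their corresponding ends are computable from $g$ and $g'$. So the segments coincide apart from end pieces of computably bounded length. Either $m$ and $n$ are computably bounded, or
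$$m=i+k+i',\qquad n=j+k+j',\qquad c^{i+s}\varepsilon=gd^{j+s}\eta\quad(0\le s\le k),$$
where $\eta$ is an edge of $J$, $k\ge0$, and $i,i',j,j'\ge0$ are computably bounded.

Write $\varepsilon=x\varepsilon_0$ and $\eta=x'\varepsilon_0$, and put $u=x^{-1}cx$ and $v=x'^{-1}dx'$. The elements $a_s=x^{-1}c^{-i-s}gd^{j+s}x'$ lie in $A$ and satisfy $a_{s+1}=u^{-1}a_sv$. Moreover, $a_k=x^{-1}c^{i'}g'd^{-j'}x'$. Thus $a_0$ and $a_k$ are determined by the bounded data, and $\Phi_{u,v}^k(a_0z)=a_kz$. Conversely, this equation for any $k\ge0$ yields a solution. Only finitely many maps $\Phi_{u,v}$ occur, and they do not depend on the input. So Proposition 10 applies. ∎

### 5.3 Roots

Results like the next one go back to Newman [New68]. We use the following observation twice. If $q$-th roots are unique, then
$$x^q=z^k\ \text{ and }\ q\nmid k\quad\Longrightarrow\quad z\text{ is a }q\text{-th power}. \tag{5}$$
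Indeed, $zxz^{-1}=x$ by uniqueness, and $1=\alpha k+\beta q$ gives $z=(x^\alpha z^\beta)^q$.

**Proposition 19.** *The group $G$ satisfies (T2).*

*Proof.* Let $E\in\{A,B\}$ and $h\in H\setminus E$ with $h^q\in E$. Then $h^q\in E\cap hEh^{-1}$. By Proposition 14(a), after conjugating in $E$ we have $h^q=z^k$, with $z$ from a fixed finite subset of $E\setminus\{1\}$. For large $q$ this is impossible by (T2) for $H$. If $q\mid k$, uniqueness of roots gives $h\in E$. If $q\nmid k$, then $z$ is a $q$-th power by (5).

Hence, for large $q$, an elliptic element has the same fixed subtree as its $q$-th power. This reduces both parts of (T2) for elliptic elements to $H$.

A hyperbolic element is a $q$-th power only if $q$ divides its translation length. Finally, let $x,y$ be hyperbolic with $x^q=y^q$. They have the same axis, and $x^{-1}y$ lies in its pointwise stabilizer $S$. By Lemmas 16, 5(a) and 9, the group $S$ is free of rank at most $r=\mathrm{rk}\,A$. Define an automorphism $\theta$ of $S*\langle z\rangle$, with $z$ a new letter, by $s\mapsto x^{-1}sx$ and $z\mapsto x^{-1}yz$. Then $\theta^k(z)=x^{-k}y^kz$, so $\theta^q(z)=z$. If $q\nmid N_{r+1}$, Lemma 2 gives $x=y$. ∎

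This settles conjugacy among powers of fixed elements in any subgroup. The passage to vectors of prime exponents is the one used for generalized Baumslag–Solitar groups in [Wß16].

**Corollary 20.** *Fix $L\le G$ and a finite set $C\subseteq L\setminus\{1\}$. Given $c,d\in C$ and $m,n\in\mathbb Z$, one can decide whether $c^m\sim_Ld^n$, and whether $c^m$ is conjugate in $L$ into $\langle d\rangle$.*

*Proof.* We may assume that $C=C^{-1}$ and $m,n>0$. Let $\Pi$ be the finite set of primes $q$ for which $q$-th roots in $G$ are not unique or some element of $C$ is a $q$-th power.

Suppose that $y^{-1}c^my=d^n$ and that a prime $q\notin\Pi$ divides $m$ or $n$. By (5) it divides both, and then $y^{-1}c^{m/q}y=d^{n/q}$ with the same $y$. So it suffices to treat exponents whose prime factors lie in $\Pi$.

For these, $\sim_L$ defines an equivalence relation on $C\times\mathbb N^\Pi$ that is preserved by translations. The differences of equivalent elements span, over $\mathbb Q$, a submodule of the free $\mathbb Q[\mathbb N^\Pi]$-module with basis $C$. Two elements are equivalent exactly when their difference lies in this submodule. By Hilbert's basis theorem it is finitely generated, so membership in it is decidable.

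For the second problem, the admissible exponents $m$ form an upward closed subset of $\mathbb N^\Pi$. Such a set is decidable by Dickson's lemma. ∎

## 6 Conjugacy in subgroups

We fix a finitely generated subgroup $L\le G$. If $g\ne1$ fixes the edge $y\varepsilon_0$ of $T$, its *value* at this edge is the conjugacy class of $y^{-1}gy$ in $A$.

Put $D=A\cap B$ and $\varphi=\psi|_D$. We have $D=A\cap tAt^{-1}$ and $\varphi(D)=A\cap t^{-1}At$. So $\varphi$ is an inert partial isomorphism of $A$ by Lemma 16. We use the terminology of Section 3.3 for this map.

Call the translates of the pair $(\varepsilon_0,t\varepsilon_0)$ *aligned*. The values $\mathbf a,\mathbf b$ of an element at an aligned pair satisfy $\mathbf a\to\mathbf b$. The edges that follow $\varepsilon_0$ in an aligned pair form the $A$-set $A/D$, and those that precede it form $A/\varphi(D)$.

Every other pair of distinct adjacent edges corresponds to cosets $E$ and $hE'$ with $E,E'\in\{A,B\}$ and $h\notin EE'$. By Proposition 14(a), there is thus a finite set $Z_0\subseteq A$ with two properties:

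- All values at such a pair are $Z_0$-special.
- If an element fixes an edge and is parabolic in the stabilizer of one of its ends, its value there is $Z_0$-special.

### 6.1 A splitting with finitely generated edge groups

The action of $L$ on $T$ itself is not suitable. For example, suppose that $A=B=H$ and that $L$ is free of rank two and not contained in $A$. Then $L\cap A$ is infinitely generated. The remedy below combines Dunwoody's resolutions [Dun85] with a minimal rank argument in the spirit of Feighn and Handel [FH99].

**Lemma 21.** *There are a cocompact $L$-tree $\mathcal S$ with finitely generated vertex and edge stabilizers, an equivariant map $\pi\colon\mathcal S\to T$ sending edges to edges, and a finite set $Z_2\subseteq A$ with the following property. If $1\ne g\in L$ fixes two distinct adjacent edges of $\mathcal S$ with the same image, then its value at this image is $Z_2$-special.*

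*Proof.* A *resolution* is a cocompact $L$-tree with finitely generated edge stabilizers, together with an equivariant map to $T$ sending edges to edges. Its vertex stabilizers are finitely generated too, because $L$ is.

Resolutions exist. By Theorem 3(c), $L$ acts freely and cocompactly on a simply connected simplicial $2$-complex. Map this complex equivariantly to $T$ so that the preimages of the midpoints of edges are tracks [Dun85]. There are finitely many orbits of tracks, and each stabilizer acts cocompactly on its track. The dual tree is a resolution.

Choose a resolution $\mathcal S$ with the least number of edge orbits. Among these, choose one for which the sum of the ranks of the edge stabilizers, one from each orbit, is least. Let $\varepsilon\ne\varepsilon'$ be adjacent edges with the same image. Folding them equivariantly [BF91] gives another resolution.

If $\varepsilon$ and $\varepsilon'$ lay in different orbits, the new edge would have stabilizer $\langle L_\varepsilon,L_{\varepsilon'}\rangle$ and the number of orbits would drop. So $\varepsilon'=y\varepsilon$ for some $y\in L$ outside $E=L_\varepsilon$. The fold replaces $E$ by $K=\langle E,y\rangle$ and leaves the other edge stabilizers unchanged. The group $K$ fixes $\pi(\varepsilon)$ and is therefore free. By minimality, $\mathrm{rk}\,K\ge\mathrm{rk}\,E$.

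We claim that $E\cap yEy^{-1}$ is cyclic. Consider the epimorphism $E*\langle z\rangle\to K$ with $z\mapsto y$. If the ranks agree, it is an isomorphism and the intersection is trivial. Otherwise the rank drops by exactly one. By Nielsen's theorem, the kernel is then the normal closure of a single element. This element is not conjugate into $E$, because $E$ embeds. So $K$ has a one-relator presentation in which $E$ is a Magnus subgroup, and Theorem 3(b) proves the claim.

The finitely generated subgroup $E$ of the free group $G_{\pi(\varepsilon)}$ has only finitely many double cosets $EyE$ with $E\cap yEy^{-1}\ne1$. There are finitely many edge orbits. So the intersections above fall into finitely many conjugacy classes of cyclic subgroups, and these give $Z_2$. ∎

We take the finite graph of groups $L\backslash\mathcal S$ and the map $\pi$ as constants. Each edge stabilizer is a finitely generated subgroup of a conjugate of $A$, so its membership problem is decidable. Hence we can compute reduced forms, and with them geodesics, translation lengths, axes and fixed vertices in $\mathcal S$. The edges of $\mathcal S$ inherit orientations and values through $\pi$.

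Each vertex stabilizer $L_x$ is finitely generated and conjugate into $H$. Thus *(T3) applies to $L_x$*. From now on, "elliptic" and "hyperbolic" refer to $\mathcal S$.

### 6.2 Hyperbolic elements

**Lemma 22.** *Given hyperbolic $u,v\in L$, it is decidable whether $u\sim_Lv$.*

*Proof.* Choose an edge $\varepsilon$ on the axis of $u$ and a fundamental segment on the axis of $v$. If $y^{-1}uy=v$, we can multiply $y$ on the right by a power of $v$ so that $y\eta=\varepsilon$ for an edge $\eta$ of this segment.

For each such $\eta$ in the orbit of $\varepsilon$, find some $y_0\in L$ with $y_0\eta=\varepsilon$. It remains to decide whether an element of $L_\varepsilon$ conjugates $u$ to $y_0vy_0^{-1}$. After a conjugation in $G$, this is an instance of Proposition 17. ∎

### 6.3 Elliptic elements

Fix a finite set $Z\supseteq Z_0\cup Z_1\cup Z_2$, and let $Z^*$ be as in Section 3.3. A *state* is an $L$-orbit of pairs $(g,\varepsilon)$, where $1\ne g\in L$ fixes the edge $\varepsilon$ of $\mathcal S$. Equivalently, it is a nontrivial conjugacy class in one of the finitely many edge groups. So equality of states is decidable, and the states with a given value form a computable finite set.

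A state is *regular* or *special* if its value is. It is *simple* if $g$ is not a proper power in $L_\varepsilon$. Every state is uniquely a power $\xi^k$ with $\xi$ simple and $k\ge1$. Only finitely many simple states are $Z^*$-special.

Two states are *adjacent* if they have representatives $(g,\varepsilon)$ and $(g,\varepsilon')$ with $\varepsilon\ne\varepsilon'$ adjacent. Since fixed subtrees are connected,
$$\text{the elements of two states are conjugate in }L\iff\text{the states are joined by a chain of adjacencies}. \tag{6}$$
A *strand* is a connected component of the adjacency graph on the regular states.

**Lemma 23.**

- (a) *A regular state adjacent to a $Z$-special state is $Z^*$-special.*
- (b) *If $\xi$ is simple and regular, all states in its strand are simple, and their $k$-th powers form the strand of $\xi^k$.*
- (c) *It is decidable whether two regular states lie in the same strand.*

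*Proof.* Let $(g,\varepsilon)$ be regular, and let $g$ fix another edge $\varepsilon'$ at the terminal vertex of $\varepsilon$. By the choice of $Z_2$, the two images in $T$ are distinct. By the choice of $Z_0$, they are aligned, so their values are related by $\to$. The same reasoning applies at the initial vertex. This proves (a).

By Proposition 11(a), the edge $\pi(\varepsilon')$ is determined by $(g,\varepsilon)$. If its value is regular, then $\varepsilon'$ is determined too, by Lemma 21. In that case we call $(g,\varepsilon')$ the *successor*. Thus each regular state has at most one successor and, symmetrically, at most one predecessor. If $g=g_0^k$ with $g_0\in L_\varepsilon$, uniqueness gives $g_0\varepsilon'=\varepsilon'$. Together with the symmetric statement, this proves (b).

Successors are computable. Let $x$ be the terminal vertex of $\varepsilon$. We compute the only possible value of the successor and list the states with that value. We keep those represented by a pair $(g',\varepsilon')$ with $\varepsilon'$ starting in $x$. Such a state is the successor exactly when it is regular and $g\sim_{L_x}g'$. This is decidable by (T3) for $L_x$.

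For (c), it suffices to decide whether $\xi'$ is an iterated successor of $\xi$. Let $\mathbf b$ be the value of $\xi'$. We follow the successors of $\xi$ and accept on reaching $\xi'$. We reject if a state repeats, if there is no successor, or if Proposition 11(b) shows that no regular path leads from the current value to $\mathbf b$. Regular paths of classes do not branch. So if the procedure never stopped, it would visit infinitely many distinct states with value $\mathbf b$. This is impossible. ∎

**Lemma 24.** *Given an elliptic element $u\ne1$, one can decide whether it fixes an edge of $\mathcal S$, and if so find one.*

*Proof.* Find a vertex $x$ fixed by $u$, and representatives $\varepsilon_1,\dots,\varepsilon_n$ of the $L_x$-orbits of edges at $x$. We must decide whether $u$ is conjugate in $L_x$ into some $L_{\varepsilon_i}$.

The elements of $L_{\varepsilon_i}$ with $Z$-special value lie in finitely many conjugacy classes of cyclic subgroups, which do not depend on the input. These are handled by the second part of (T3) for $L_x$.

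If $u$ has a regular value at an edge at $x$, then it is loxodromic in $G_{\pi(x)}\cong H$. So Proposition 14(b) gives a finite list containing all such values. They determine finitely many conjugacy classes of the groups $L_{\varepsilon_i}$. We compare these with $u$ by the first part of (T3) for $L_x$. In a positive case, the edge is found by search. ∎

**Proposition 25.** *The group $G$ satisfies (T3).*

*Proof.* Let $C\subseteq L$ contain one element from each simple $Z^*$-special state. Say that a state $\xi^k$, with $\xi$ simple, is *anchored* if $\xi$ is $Z^*$-special or lies in a strand that contains a $Z^*$-special state. This is decidable by Lemma 23(b) and (c). For an anchored state we can find $c'\in C$ such that its element is conjugate in $L$ to $c'^k$.

If a state is not anchored, then no member of its strand is adjacent to a $Z$-special state, by Lemma 23(a) and (b). By (6), its strand then consists of all states whose elements are conjugate in $L$ to its element.

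*Conjugacy.* Let $u,v\in L$ be nontrivial. By Lemma 22 we may assume that both are elliptic. Apply Lemma 24 to both.

- If neither fixes an edge, each fixes a unique vertex. They are conjugate exactly when these vertices lie in the same orbit and, after one has been moved to the other, the elements are conjugate in its stabilizer. This is decidable by (T3) for that stabilizer.
- If exactly one fixes an edge, they are not conjugate.
- If both fix edges, we obtain two states. If both are anchored, Corollary 20 decides the question. Otherwise $u\sim_Lv$ exactly when both states are regular and lie in the same strand, and Lemma 23(c) applies.

*Conjugacy into $\langle c\rangle$.* We may assume that $c$ and the input $u$ are nontrivial. If $c$ is hyperbolic, translation lengths leave at most two possible exponents, and we use the conjugacy algorithm. So let $c$ fix a vertex $x$. We may assume that $u$ is elliptic.

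If $u$ fixes no edge, we check that its fixed vertex lies in the orbit of $x$. We then move it to $x$ and apply (T3) for $L_x$.

If $u$ fixes an edge, the answer is no unless some power $c^j$ with $j\ge1$ fixes an edge. In that case we choose $Z$ from the start so that the value of $c^j$ at one such edge is $Z$-special. Let $\xi^k$ be a state of $u$. If $u\sim_Lc^m$, then $\xi^{kj}$ is joined to a $Z$-special state by (6), so it is anchored, and so is $\xi^k$. We therefore reject if $\xi^k$ is not anchored. Otherwise $u\sim_Lc'^k$ for a known $c'\in C$, and we apply Corollary 20 to $C\cup\{c\}$. ∎

### 6.4 Proof of the main theorems

**Corollary 26** (Theorems A and B). *Let $L$ be a finitely generated subgroup of a one-relator group and $c\in L$. Then conjugacy in $L$ and conjugacy in $L$ into $\langle c\rangle$ are decidable.*

*Proof.* After discarding a free factor, we may assume that the one-relator group is finitely generated. If it has torsion, then $L$ is hyperbolic by Theorem 3(d) and has decidable conjugacy problem. If $c$ has infinite order, its stable translation length is positive, so $u\sim_Lc^m$ bounds $|m|$ in terms of $|u|$. If $c$ has finite order, there are finitely many powers to test.

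In the torsion-free case we show that the one-relator group is tame, by induction on the length of the relator. This is clear for free groups. Otherwise Lemma 4 embeds it in a group $G$ as in (1), where $H$ is tame by induction. Propositions 18, 19 and 25 show that $G$ is tame. Hence so is every finitely generated subgroup of $G$. ∎

## Conclusion and open questions

Every finitely generated subgroup of a one-relator group has decidable conjugacy problem, which answers Problem 1.8.2 of [LN25]. The algorithm never decides membership in the subgroup itself. It restricts conjugators only inside free edge groups, where the carries lie, and inside vertex groups, where induction applies.

**Open questions.**

- Our algorithm uses constants that we have not shown how to compute. Can they be computed from a finite presentation of $L$ together with its embedding?
- Is the conjugator length of every such subgroup bounded by a tower of exponentials of logarithmic height?
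- Does every finite extension of such a subgroup have decidable conjugacy problem?
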